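# The distribution of a-numbers of hyperelliptic curves in odd characteristic

Claude

*Autonomous unpublished manuscript*

**Abstract.** For every odd prime p and every sufficiently large fixed power q of p, we determine the limiting distribution of the a-number of a hyperelliptic curve over F_q as the genus grows. The proportion of ordinary curves tends to ∏_{i=1}^{(p−1)/2}(1−q^{1−2i}). For p = 3 we treat every q, proving a conjecture of Garton, Thunder and Weir. We also show that the non-ordinary hyperelliptic locus is irreducible in large genus.

## 1. Introduction

Let $p=2n+1$ be prime and let $q$ be a power of $p$. Fix $\epsilon\in\{1,2\}$. Let $\pi_g(r)$ be the proportion of monic squarefree $f\in\mathbb F_q[x]$ of degree $2g+\epsilon$ for which $y^2=f(x)$ has $a$-number $r$.

### Previous results

Cais, Ellenberg and Zureick-Brown [CEZB] proved that a random principally quasi-polarized $p$-divisible group has $a$-number $r$ with limiting probability
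$$q^{-\binom{r+1}2}\prod_{i\ge1}(1+q^{-i})^{-1}\prod_{i=1}^r(1-q^{-i})^{-1}.\tag{1}$$
They asked whether $\lim_g\pi_g(0)$ exists and what its value is. Their data disagreed with (1), suggesting $1-1/3$ for $q=3$ and $(1-1/5)(1-1/125)$ for $q=5$. They also raised the question of irreducibility of the non-ordinary locus in the hyperelliptic moduli space $\mathcal H_g$.

The best result since then is due to Garton, Thunder and Weir [GTW]; see also the survey [E]. For $p=3$ they found the exact distribution over *cubefree* $f$, and deduced that the nonempty strata with $a=r>0$ have codimension $2r-1$. For squarefree $f$ they obtained bounds and conjectured the limit. I know of no odd $q$ for which $\lim_g\pi_g(0)$ had been shown to exist.

### New results

Define $\pi(r)$ by
$$\sum_{r\ge0}\pi(r)u^r=\prod_{i=1}^{n}\frac{(1-q^{1-2i})(1+q^{-i}u)}{1-q^{-n-i}u}.\tag{2}$$

**Theorem 1.** There is an absolute constant $A$ such that, for every odd $p$, every power $q$ of $p$, and every $g\ge12p^5$,
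$$\sum_{r\ge0}|\pi_g(r)-\pi(r)|\le\left(p^{Ap^2}q^{-1/(48p^3)}\right)^g.$$
Thus for each fixed $q>p^{48Ap^5}$ we have $\pi_g\to\pi$ exponentially fast. In particular,
$$\lim_{g\to\infty}\pi_g(0)=\prod_{i=1}^{(p-1)/2}(1-q^{1-2i}).$$

**Theorem 2.** If $p=3$, then $\pi_g(r)\to\pi(r)$ for every $q$. That is, the limit is $1-q^{-1}$ for $r=0$ and $q^{1-2r}(1-q^{-2})$ for $r>0$, as conjectured in [GTW].

**Corollary 3.** Let $g\ge12p^5$. The non-ordinary locus of $\mathcal H_g$ over $\overline{\mathbb F}_p$ is irreducible. Moreover, put $\gamma(r)=\sum_{i=1}^r\min(i,n+1)$. If also $g>48p^3\gamma(r)$, then the locus $a=r$ has codimension $\gamma(r)$ and exactly one component of maximal dimension.

The law (1) is the formal limit of (2) as $n\to\infty$. By Theorem 1, it fails for hyperelliptic curves in every odd characteristic.

For $p\ge5$ and small $q$, convergence is **not** proved here. Formula (2) nevertheless fits the data. For $q=5$ and $r=0,1,2$ it gives $0.79360,\ 0.19808,\ 0.00824$, against $0.79353,\ 0.19817,\ 0.00822$ observed in genus 25 in [CEZB].

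### Method

The $a$-number is read off from a symplectic bundle $E_F$ of rank $p-1$ on $\mathbb P^1$, and we prove that this bundle equidistributes. We embed a linear subfamily of curves into a larger linear family, in which the bundle undergoes a random Hecke modification at a prime of large degree. A Lefschetz estimate shows that the original family, the subfamily and the larger family have nearly the same statistics. The transversality it requires comes from the Witt algebra.

The bundle of exact differentials and its pairing come from Raynaud [R]. For $p=3$, our bundle is a form of the height construction of [GTW]. Lemma 10 is a variant of the Hooley–Katz estimate [HK]. Playing cohomological vanishing against exponential Betti bounds follows [EVW] and [ST].

Throughout, $C$ denotes a quantity $p^{O(p^2)}$, with absolute implied constant, which may change from line to line.

## 2. The symplectic bundle

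Work over a field $k$ of characteristic $p$. Let $\Phi:\mathbb P^1_x\to\mathbb P^1_t$ be the map $t=x^p$. Let $\mathsf c:k(x)\to k(t)$ extract the coefficient of $x^{p-1}$ in the basis $1,x,\dots,x^{p-1}$.

The Cartier operator $\Phi_*\Omega\to\Omega$ sends $h\,dx$ to $\mathsf c(h)\,dt$. Its kernel is the bundle $B\cong\mathcal O(-1)^{2n}$ of locally exact forms. It carries the alternating pairing
$$\langle du,h\,dx\rangle=\mathsf c(uh)\,dt.$$
In a coordinate $z=x-s$ or $z=1/x$, with $\tau=z^p$, the value $\langle dz^a,dz^b\rangle$ is $b\,\tau^{(a+b)/p}d\tau/\tau$ if $p\mid a+b$, and is $0$ otherwise.

For a nonzero binary form $F$ of degree $d$, write $F^p=F^{(p)}(t)$. Let $D_F$ be the degree $d$ divisor of $F^{(p)}$ on $\mathbb P^1_t$. Put
$$B_F=B\cap\Phi_*\Omega(-n\operatorname{div}F),\qquad\text{so that}\quad B(-D_F)\subset B_F\subset B.$$

Suppose $F$ is cubefree. At a point of multiplicity $e\le2$, the bundle $B_F$ has basis $dz^a$, where $ne<a\le ne+p$ and $a\ne p$. This index set is stable under $a\mapsto(e+1)p-a$. So $\langle\,,\rangle/F^{(p)}$ is a perfect pairing on $B_F$ with values in $\mathcal O(-2-d)$.

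The Cartier operator is surjective on $\Phi_*\Omega(-n\operatorname{div}F)$, since $ne<p$. Hence the $B_F$ form a family of vector bundles over the space of cubefree forms. For even $d$ we get a symplectic bundle
$$E_F=B_F(1+d/2).$$

By the Grothendieck–Harder classification, every symplectic bundle of rank $2n$ on $\mathbb P^1$ is isomorphic to a unique
$$E_\lambda=\bigoplus_{i=1}^n\bigl(\mathcal O(\lambda_i)\oplus\mathcal O(-\lambda_i)\bigr),\qquad\lambda_1\ge\dots\ge\lambda_n\ge0.$$
Write $|\lambda|=\sum\lambda_i$. Since $E_F\subset\mathcal O(d/2)^{2n}$, only types with $\lambda_1\le d/2$ occur.

**Lemma 4.** If $F$ is squarefree of degree $d=2g+2$ and $E_F\cong E_\lambda$, then $y^2=F$ has $a$-number $|\lambda|$.

*Proof.* The $a$-number is the dimension of the space of exact holomorphic differentials. The holomorphic differentials are $h\,dx/y=y^{-p}hF^n\,dx$ with $\deg h\le g-1$. Such a form is exact precisely when $hF^n\,dx$ is. These $h$ make up $H^0(B_F(d/2))=H^0(E_F(-1))$, which has dimension $|\lambda|$. ∎

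### A local deformation

Let $z=x-s$, and suppose that the cubefree form $F$ satisfies
$$F\equiv zw\pmod{z^{p+1}},\qquad w=w_0+w_1z\ne0.\tag{3}$$
Put $f=F/z$. The map $hf^n\,dz\mapsto h$ identifies the fibre of $B_f$ at $\tau=0$ with
$$H=\{h\in k[z]/z^p:\mathsf c(hw^n)=0\}.$$
Let $(\,,)$ be the symplectic form on $H$ induced by $\langle\,,\rangle/(f^p\,d\tau)$.

Set $A_wu=wu'+\frac12w'u$, so that
$$A_wz^j=jw_0z^{j-1}+(j+\tfrac12)w_1z^j.$$
This operator on $k[z]/z^p$ has rank $p-1$. Since $d(uf^{n+1})=(fu'+\frac12f'u)f^n\,dz$, its image is $H$, and
$$(A_wu,h)=\mathsf c(uh).\tag{4}$$

The span $L$ of $1,\dots,z^{n-1}$ lies in $H$. Each element of $L$ equals $A_wu$ for some $u$ of degree at most $n$, so $L$ is Lagrangian by (4). The image $H\cap(z^n)$ of $B_F$ is a complementary Lagrangian. The Lagrangians transverse to $L$ are therefore parametrized by symmetric $n\times n$ matrices $S$:
$$\Lambda_S=\Big\{h=\sum h_az^a\in H:\ h_a=\sum_{b=0}^{n-1}S_{ab}\,(h,z^b)\ \text{ for }0\le a<n\Big\}.\tag{5}$$

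Let $B_{F,S}\subset B_f$ be the preimage of $\Lambda_S$. The construction has the following properties.

* The $B_{F,S}$ form a family of bundles on which $\langle\,,\rangle/F^{(p)}$ is perfect.
* $B_{F,0}=B_F$, and $B(-D_F)\subset B_{F,S}\subset B$.
* The stalk of $B_{F,S}\subset B$ at $\tau=0$ depends only on the pair $(F\bmod z^{p+2},\,S)$.
* This stalk is **unchanged when that pair is multiplied by a nonzero scalar**. Indeed, scaling $F$ scales the form (4) by the inverse scalar.

## 3. Random symplectic bundles

For symplectic bundles of rank $2n$ over $\mathbb F_q$, define
$$\mu_n(E)=\frac{c_n}{|\operatorname{Aut}E|},\qquad c_n=|\mathrm{Sp}_{2n}(\mathbb F_q)|\prod_{i=1}^n(1-q^{1-2i}).$$

**Lemma 5.** The series $\sum_\lambda\mu_n(E_\lambda)u^{|\lambda|}$ equals (2). In particular $\mu_n$ is a probability measure, and $\mu_n(|\lambda|\ge a)\le2q^{-a}$.

*Proof.* Let $P_\lambda\subset\mathrm{Sp}_{2n}$ be the parabolic subgroup defined by $\lambda$. Then
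$$|\operatorname{Aut}E_\lambda|=|P_\lambda(\mathbb F_q)|\,q^{\sum_i(2n+2-2i)\lambda_i}.$$
Put $v=1/q$ and $(a)_r=\prod_{j=0}^{r-1}(1-av^j)$. Take the classical generating function for sublattices of $\mathbb F_q[[t]]^r$, sorted by elementary divisors, and replace $q$ by $1/q$. This gives
$$\sum_{\lambda_1\ge\dots\ge\lambda_r\ge0}|(\mathrm{GL}_r/P_\lambda)(\mathbb F_q)|\,q^{-\sum_i(r+1-2i)\lambda_i}\,w^{|\lambda|}=\frac1{(w)_r},$$
where now $P_\lambda\subset\mathrm{GL}_r$.

Group the symplectic types by their number $r$ of nonzero parts. There are $\binom nr_q\prod_{i=n-r+1}^n(1+q^i)$ isotropic $r$-planes. With $b=v^{n+1}u$, our series divided by $\mu_n(E_0)$ is
$$\sum_r\binom nr_q\prod_{i=n-r+1}^n(1+q^i)\,\frac{(bv^{n-r})^r}{(bv^{n-r})_r}
=\frac1{(b)_n}\sum_r\binom nr_v\,b^r(-v^{-n})_r(b)_{n-r}
=\frac{(-vu)_n}{(b)_n}.$$
The last step is the $q$-Vandermonde identity. Finally, (2) equals $1$ at $u=1$ and $2$ at $u=q$. ∎

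For a closed point $\mathfrak p$ and a Lagrangian $\Lambda\subset E|_{\mathfrak p}$, let $E^\Lambda\subset E$ be the preimage of $\Lambda$.

**Lemma 6.** Let $\mathfrak p$ have even degree $m$, and let $E=E_\lambda$ with $\lambda_1\le m/4$. Choose $\Lambda$ uniformly among the Lagrangians transverse to a given one. Then the law of the symplectic bundle $E^\Lambda(m/2)$ is within $\ell^1$-distance $O(nq^{-m/4})$ of $\mu_n$.

*Proof.* All but a proportion $O(q^{-m})$ of Lagrangians are transverse to a given one. So we may take the given one to be the fibre of $L_0=\bigoplus\mathcal O(\lambda_i)$.

Then $\Lambda$ is the graph of a uniform element of $H^0(\mathrm{Sym}^2L_0|_{\mathfrak p})$. This space surjects onto $H^1((\mathrm{Sym}^2L_0)(-\mathfrak p))$. Hence $E^\Lambda(m/2)$ is a uniformly random symplectic extension of $L^\vee$ by
$$L=\bigoplus\mathcal O(-a_i),\qquad a_i=m/2-\lambda_i\ge m/4.$$
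Since $H^0(\mathrm{Sym}^2L)=0$, such extensions have no automorphisms. So the law $\nu_L$ of this bundle satisfies
$$\nu_L(\mathcal E)\ \propto\ \#\{\text{Lagrangian subbundle embeddings }L\to\mathcal E\}\big/|\operatorname{Aut}\mathcal E|.$$

Put $a=a_1$ and $L=\mathcal O(-a)\oplus L'$. For a symplectic bundle $\mathcal E'$ of rank $2n-2$, define
$$\mathsf K(\mathcal E',\mathcal E)=q^{2n-1-2na}\,\frac{|\operatorname{Aut}\mathcal E'|}{|\operatorname{Aut}\mathcal E|}\,\#\{s:\mathcal O(-a)\to\mathcal E\text{ nowhere zero},\ s^\perp/s\cong\mathcal E'\}.$$
This is a Markov kernel. Indeed, triples $(\mathcal E,\,s,\,s^\perp/s\cong\mathcal E')$ are torsors under a central extension of $\mathcal E'(-a)$ by $\mathcal O(-2a)$. Their groupoid therefore has mass $q^{-\chi(\mathcal E'(-a))-\chi(\mathcal O(-2a))}=q^{2na-2n+1}$.

Since $\mathrm{Ext}^1(L',\mathcal O(-a))=0$, every Lagrangian embedding $L'\to s^\perp/s$ has the same positive number of lifts to $s^\perp$. Thus $\nu_L=\nu_{L'}\mathsf K$.

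If $\mathcal E$ has type $\lambda'$ with $\lambda'_1<a$, Möbius inversion shows that $\mathcal E(a)$ has exactly $q^{2n(a+1)}(1-q^{-2n})(1-q^{1-2n})$ nowhere vanishing sections. Also
$$c_n/c_{n-1}=q^{4n-1}(1-q^{-2n})(1-q^{1-2n}).$$
So the probability measures $\mu_{n-1}\mathsf K$ and $\mu_n$ agree at all such $\mathcal E$. Lemma 5 now gives
$$\|\nu_L-\mu_n\|_1\le\|\nu_{L'}-\mu_{n-1}\|_1+4q^{-a}.$$
Induction on $n$ completes the proof. ∎

## 4. A vanishing theorem

Let $x_1,\dots,x_N\in k$ be algebraically independent over $\mathbb F_p$. Put
$$t_i=x_i^p,\qquad\Pi=\prod_i(x-x_i),\qquad\rho=p(p+1)/2.$$
Multiplication of forms sends a local section $\phi$ of $(\mathrm{Sym}^2B_\Pi)(D_\Pi)$ to a quadratic differential of order at least $2n-p=-1$ at $x_i$. Let $\mathrm{res}_i(\phi)$ be its coefficient of $dx^2/(x-x_i)$.

**Proposition 7.** Let $\Delta$ be an effective divisor on $\mathbb P^1_t$ avoiding the $t_i$, and suppose $N>\rho(\deg\Delta+2\rho)$. Let
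$$\phi\in H^0\bigl((\mathrm{Sym}^2B_\Pi)(D_\Pi+\Delta)\bigr),\qquad\eta\,dx\in H^0\bigl(\Omega(\Phi^*\Delta)\bigr).$$
If $\mathrm{res}_i(\phi)=\eta(x_i)$ for all $i$, then $\phi=0$.

We first prove two lemmas. Write $K=k(x)$ and $\kappa=k(t)$. The Witt algebra $K\partial_x$ acts $\kappa$-linearly, by Lie derivatives, on $K\,dx$ and on the generic fibre $Y$ of $\mathrm{Sym}^2B$.

Fix $i$, and put $z=x-x_i$ and $\omega_a=z^a\,dz/z$. The operators $L_j=z^{j+1}\partial_x$ satisfy $L_j\omega_a=(a+j)\omega_{a+j}$. For $\nu\in\mathbb Z$, the $\nu$-eigenspace of $L_0$ in $Y$ consists of the symmetric tensors
$$[\varphi]_\nu=\sum_{a\bmod p}\varphi(a)\,\omega_a\otimes\omega_{\nu-a},\qquad\varphi:\mathbb F_p\to\kappa,\quad\varphi(a)=\varphi(\nu-a),\quad\varphi(0)=0.$$
Such a $\varphi$ is uniquely a polynomial in $u=a(\nu-a)$ of degree at most $n$ without constant term. Let $Y_r$ be the span, over all $\nu$, of the $[\varphi]_\nu$ with $\deg_u\varphi\le r$. It has dimension $rp$.

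**Lemma 8.** The Witt submodules of $Y$ are exactly $0=Y_0\subset Y_1\subset\dots\subset Y_n=Y$.

*Proof.* We have $L_j[\varphi]_\nu=[\tilde\varphi]_{\nu+j}$, where
$$\tilde\varphi(a)=a\varphi(a-j)+(\nu+j-a)\varphi(a).$$
If $\varphi=a^{2r}+\cdots$, then $\tilde\varphi=(\nu+j-2rj)a^{2r}+\cdots$. So each $Y_r$ is a submodule.

For $1\le r\le n$, neither $2r$ nor $2r-1$ is divisible by $p$. Hence, for $p\nmid\nu$, the operators $L_{\pm\nu}$ are filtered isomorphisms between the eigenspaces of weights $0$ and $\nu$. A submodule is therefore determined by its weight $0$ part.

Let $\varphi$ be an element of that part of maximal degree $2r$ in $a$. Then
$$L_{-j}L_j\varphi=-a^2\bigl(\varphi(a+j)+\varphi(a-j)-2\varphi(a)\bigr).$$
This is a polynomial in $j$ of degree less than $p$. Interpolating over $j\in\mathbb F_p$ shows that the submodule contains $a^2\varphi^{(2l)}$ for $1\le l\le r$. These have degrees $2r,2r-2,\dots,2$, so the submodule is $Y_r$. ∎

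For lattices $\mathcal L,\mathcal L'$ in the same space over the local ring at $t_i$, write $[\mathcal L:\mathcal L']\in\mathbb Z$ for their relative length. It is positive when $\mathcal L\supsetneq\mathcal L'$.

**Lemma 9.** At $t_i$ we have $\bigl[\,Y_r\cap\tau^{-1}\mathrm{Sym}^2B_\Pi:\ Y_r\cap\mathrm{Sym}^2B\,\bigr]=-\min(r,n-r)$.

*Proof.* Both lattices and $Y_r$ are graded by degree in $z$. In degree $\nu$, the lattice $\mathrm{Sym}^2B$ is spanned by the $\omega_a\omega_b$ with $a+b=\nu$, $a,b\ge1$ and $p\nmid ab$. The lattice $\tau^{-1}\mathrm{Sym}^2B_\Pi$ is spanned by the $\tau^{-1}\omega_a\omega_b$ with $a+b=\nu+p$, $a,b\ge n+1$ and $p\nmid ab$.

These two spaces are both zero for $\nu\le0$, and both have dimension $n$ for $\nu\ge p$. In between, their dimensions are respectively
$$J(\nu)=\lfloor\nu/2\rfloor,\qquad J'(\nu)=\lceil\nu/2\rceil-\mathbf 1_{\nu>n}.$$
Each space is defined by the vanishing of $\varphi$ at some of the $n$ nonzero values of $u$. By interpolation, their intersections with $Y_r$ have dimensions $\max(0,J-n+r)$ and $\max(0,J'-n+r)$.

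Now $J'-J$ equals $1$ at odd $\nu\le n$, equals $-1$ at even $\nu$ with $n<\nu\le2n$, and vanishes elsewhere. The index is therefore
$$\#\{l>n-r:\ 2l-1\le n\}-\#\{n-r<l\le n:\ 2l>n\}=-\min(r,n-r).\qquad∎$$

*Proof of Proposition 7.* Multiplying $\phi$ and $\eta$ by a polynomial in $t$, we may assume $\Delta=\delta\cdot\infty$. The assertion is linear algebra over $\mathbb F_p(x_1,\dots,x_N)$, so we take $k$ to be this field.

Let $\mathcal U=\mathrm{Sym}^2B\oplus\Phi_*\Omega$. It has rank $\rho$ and no global sections, so its subsheaves have degree at most $0$. Let
$$\mathcal M\subset\mathcal M^+=(\mathrm{Sym}^2B_\Pi)(D_\Pi)\oplus\Phi_*\Omega$$
be the subsheaf defined by the conditions $\mathrm{res}_i(\phi)=\eta(x_i)$. Let $U_j$ be the $\kappa$-span of $H^0(\mathcal M(j\infty))$. Suppose for a contradiction that $U_\delta\ne0$.

Consider the derivations of $K$ given by
$$\partial_i=\partial/\partial x_i,\qquad\nabla_l=x^l\partial_x+\sum_ix_i^l\,\partial_i\quad(0\le l<p).$$
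They act on differentials relative to $k$, commute with $d$, and kill $t$ and every $t_i$.

Let $\nabla$ be one of them, and suppose $\nabla z=\varepsilon z+O(z^2)$ for $z=x-x_i$. Then $\nabla$ preserves the stalk of $\mathcal M^+$ at $t_i$. It acts on both $\mathrm{res}_i(\phi)$ and $\eta(x_i)$ by the rule $r\mapsto\nabla r+\varepsilon r$, so it also preserves the stalk of $\mathcal M$. This applies to every $\nabla_l$, and to $\partial_{i'}$ for $i'\ne i$.

The remaining derivation $\partial_i$ preserves $\mathcal U$, and at $t_i$ we have $\tau\mathcal U\subset\mathcal M\subset\tau^{-1}\mathcal U$. So $(t-t_i)^2\partial_i$ preserves that stalk of $\mathcal M$. At infinity, $t^{-1}x^l\partial_x$ is a regular vector field. It follows that all the operators $\nabla_l$ and $(t-t_i)^2\partial_i$ map $H^0(\mathcal M(j\infty))$ into $H^0(\mathcal M((j+2)\infty))$.

For some $j$ with $\delta\le j<\delta+2\rho$ we have $U_j=U_{j+2}$. Call this nonzero space $U$. It is stable under all the $\partial_i$ and $\nabla_l$, hence under the Witt algebra.

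By Lemma 8, the composition factors of $Y$ have dimension $p$. Those of $K\,dx$ have smaller dimension, because the exact forms are a proper nonzero submodule. Thus $U=Y_r\oplus U'$ for some $r$ and some submodule $U'\subset K\,dx$.

We claim that $[U\cap\mathcal M:U\cap\mathcal U]\le-1$ at each $t_i$. By Lemma 9, the corresponding index for $\mathcal M^+$ is $-\min(r,n-r)$. This proves the claim when $0<r<n$. In the other cases it suffices to find a local element of $U\cap\mathcal M^+$ outside $\mathcal M$.

* If $r=n$, take $(\tau^{-1}\omega_{n+1}^2,\,0)$.
* If $r=0$, then $U'\ne0$. The operator $\partial_x$ on $K\,dx$ is nilpotent with kernel $\kappa\,dx$, so $dx\in U'$. Take $(0,\,dx)$.

Therefore $\deg(U\cap\mathcal M)\le-N$. But $U$ is spanned by sections of $\mathcal M(j\infty)$, so $\deg(U\cap\mathcal M)\ge-j\rho$. This contradicts the hypothesis on $N$. ∎

## 5. Hyperplane sections

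Fix an algebraically closed field $\mathbb K$ of infinite transcendence degree over $\mathbb F_q$. Call a point $v\in V(\mathbb K)$ of an $\mathbb F_q$-vector space *$c$-generic* if $\operatorname{trdeg}\mathbb F_q(v)>\dim V-c$.

Let $X\subset V\setminus0$ be a locally closed cone and $\ell$ a nonzero linear form, both defined over $\mathbb F_q$. Call $(X,\ell)$ *locally trivial at $v$* if there are

* a smooth morphism $V'\to V_{\mathbb K}$ whose image contains $v$, and
* a morphism $\theta:V'\to Z$ to a $\mathbb K$-scheme of finite type,

such that $(\ell,\theta):V'\to\mathbb A^1\times Z$ is smooth and $X$ pulls back to the preimage of a locally closed subset of $Z$.

For a nontrivial additive character $\psi$ of $\mathbb F_q$, put
$$\mathcal S_k=\sum_{v\in X(\mathbb F_{q^k})}\psi(\operatorname{Tr}\ell(v))=\frac{q^k\,|(X\cap\ker\ell)(\mathbb F_{q^k})|-|X(\mathbb F_{q^k})|}{q^k-1}.\tag{6}$$

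**Lemma 10.** Let $c<\dim V$. If $(X,\ell)$ is locally trivial at every $c$-generic point, then $\mathcal S_k=O(q^{k(\dim V-c/2)})$ as $k\to\infty$.

*Proof.* Put $R=\dim V$. Let $\mathcal F$ be the constant $l$-adic sheaf on the projectivization of $X$, extended by zero to $\mathbb P=\mathbb P(V)$. Let $i:H\to\mathbb P$ be the hyperplane $\ell=0$. Let $\Theta$ be the cone of the natural map $i^*\mathcal F(-1)[-2]\to i^!\mathcal F$.

That map is compatible with smooth pullback. It is an isomorphism along $0\times Z$ for sheaves on $\mathbb A^1\times Z$ pulled back from $Z$. So the support of $\Theta$ has dimension at most $R-1-c$.

Artin's vanishing theorem, applied to the affine inclusion $\mathbb P\setminus H\to\mathbb P$, also gives $\dim\operatorname{supp}\mathcal H^b(\Theta)\le R-b$. Combining the two bounds, $H^a(H,\mathcal H^b\Theta)=0$ for $a>(R-b)+(R-1-c)$. Hence $H^j(H,\Theta)=0$ for $j\ge2R-c$.

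Artin's theorem further gives $H^j(\mathbb P\setminus H,\mathcal F)=0$ for $j\ge R$. So the Gysin map
$$H^{j-2}(H,\mathcal F)(-1)\to H^j(\mathbb P,\mathcal F)$$
is an isomorphism for $j>2R-c$. These terms cancel in the trace formula for (6). By Deligne's theorem, the remaining Frobenius eigenvalues have absolute value at most $q^{R-c/2}$. ∎

### The families

Let $d\ge24p^5$ be even, and put $m=4\lfloor d/(24p^3)\rfloor$. Then
$$m\ge4p^2,\qquad d/(12p^3)\le m\le d/(6p^3).$$
Fix an irreducible $P\in\mathbb F_q[x]$ of degree $m$, with residue field $\mathbb F_P$. Fix an effective divisor $G$ on $\mathbb P^1_x$, defined over $\mathbb F_q$, with $\deg G<m$. Regard $P$ as a binary form and put $M=G+(p+2)\operatorname{div}P$.

Let $V_0$ be the space of forms of degree $d$ vanishing on $G$. Let $T_j(F)\in\mathbb F_P$ be the $j$-th Taylor coefficient of $F$ at the root $x\bmod P$. The map $(T_0,\dots,T_{p+1}):V_0\to\mathbb F_P^{\,p+2}$ is surjective.

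We use two sequences of *steps*. Each step passes from a space $V$ to the kernel of a coordinate $\beta:V\to\mathbb F_P$.

* **Type I.** Starting from $V_0$, impose successively $T_3=0,\dots,T_p=0$, and last $T_0=0$. Call the resulting space $V_*$.
* **Type II.** Starting from $V_1=V_*\times\{\text{symmetric }n\times n\text{ matrices }S\text{ over }\mathbb F_P\}$, set the independent entries of $S$ to zero one at a time. This also ends at $V_*$.

A cubefree $F\in V_*$ satisfies (3) at every root $s$ of $P$. Geometrically, $S$ is a tuple $(S_s)$ indexed by these roots. Applying (5) at each root gives a bundle $B_{F,S}$. Put $E_{F,S}=B_{F,S}(1+d/2)$.

For each space $V$ above, let $X_\lambda\subset V$ be the set where $F$ is cubefree and the bundle $E_F$, respectively $E_{F,S}$, has type $\lambda$. By §2 it is a locally closed cone defined over $\mathbb F_q$. The two definitions agree on $V_*$.

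**Proposition 11.** Let $(V,\beta)$ be a step, let $\xi\in\mathbb F_P^\times$, and put $\ell=\operatorname{Tr}_{\mathbb F_P/\mathbb F_q}(\xi\beta)$. Then $(X_\lambda,\ell)$ is locally trivial at every $3m$-generic point.

*Proof.* Over $\mathbb K$ we have $\ell=\sum_s\xi_s\beta_s$, with every $\xi_s\ne0$. Let $v=(F,S)$ be $3m$-generic; in type I, ignore $S$ throughout. There is a root $s$ of $P$ at which one of the following holds:

(a) $F$ has multiplicity at most 2 at $s$;

(b) the step has type II and $\beta_s(v)\ne0$.

Indeed, otherwise $v$ lies in the subspace $T_0=T_1=T_2=0$ (type I) or $T_1=T_2=\beta=0$ (type II). Each has codimension $3m$. Fix such a root $s$ and one of the two cases.

Put $b=(p+3)m$. The coefficients of $F$ have transcendence degree at least $d+1-b$. So $F$ has at least $d-b$ algebraically independent roots. At least $d-2b$ of these are simple. Call the simple ones $x_1,\dots,x_N$, and use the notation of §4.

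*1. Separating the roots.* Factor $F=F_1F_2$, where $F_2=\Pi\cdot(x-s)^{\operatorname{ord}_sF}$ in case (a) and $F_2=\Pi$ in case (b). Let $V'$ parametrize the triples $(F_1,F_2,S)$ of these degrees such that:

* $(F_1F_2,S)\in V$, the forms $F_1,F_2$ are coprime, and $F_2$ is cubefree;
* in case (a), $F_1(s)\ne0$ and $F_2$ is nonzero at the other roots of $P$;
* in case (b), $\beta_s\ne0$ and $F_2$ is nonzero at all roots of $P$.

Multiplication of coprime forms is smooth, so $V'\to V_{\mathbb K}$ is smooth.

Let $W$ parametrize the triples $(F_1,\,F_2|_M,\,S)$ with $F_1\ne0$ that satisfy the equations defining $V$, together with $F_1(s)\ne0$ in case (a) or $\beta_s\ne0$ in case (b). Since $N\ge\deg M$, restriction of $F_2$ to $M$ is a surjective linear map. So $V'\to W$ is smooth.

In case (a), the pair $(F\bmod z^{p+2},\,S_s)$ ranges freely over a vector space on which $\beta_s$ is a nonzero linear form. Thus $W$ is the product of this vector space and a scheme $W_0$ recording the remaining data.

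In case (b), scaling that pair, with $F_1$ fixed, gives $W=\mathbb G_m\times W_0$, with first coordinate $\beta_s$.

In both cases, the map $V'\to\mathbb A^1\times W_0$ with first coordinate $\ell$ is smooth.

*2. Recording the bundle.* Over $V'$, let $B'\subset B$ be the bundle modified only at the roots of $F_2$. That is, $B'=B_{F_2}$, except that for type II in case (a) we use (5) at $s$. It has a perfect alternating form with values in $\mathcal O(-2-\deg F_2)$. It equals $B$ near $D=D_{F_1}$.

Let $\mathcal B\to W_0$ be the stack of rank $2n$ bundles $\mathcal E$ with such a form, together with an isomorphism between the $\mathrm{PGSp}_{2n}$-torsors of $\mathcal E|_D$ and $B|_D$. It is smooth over $W_0$, since obstructions lie in an $H^2$ on a curve. Its relative first-order deformations are classified by $H^1(\mathfrak{sp}(\mathcal E)(-D))$. The family $B'$ defines a morphism $\theta:V'\to\mathcal B$.

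Membership in $X_\lambda$ depends only on the image under $\theta$. First, $F$ is cubefree if and only if $F_1$ is. In that case, $B_{F,S}$ is the preimage in $B'$ of a submodule of $B|_D$. By the properties listed in §2, this submodule depends only on the point of $W_0$; in case (b) we use scaling invariance. The identification $B'|_D\cong B|_D$ is recorded only up to units of $\mathcal O_D$, but these preserve every submodule.

*3. Smoothness of $(\ell,\theta)$ at the given point.* By part 1, it suffices to show that the tangent vectors killed by $V'\to W$ surject onto $H^1(\mathfrak{sp}(B')(-D))$. Let
$$\mathcal T=\Big\{(a_i)\in\mathbb K^N:\ \sum_ia_i\,\eta(x_i)=0\ \text{ for all }\eta\in H^0(\mathcal O(M))\Big\}.$$
For $a\in\mathcal T$, the function $\sum a_i/(x-x_i)$ vanishes on $M$, as its Taylor expansions show. So
$$\delta F_2=F_2\sum_i\frac{a_i}{x-x_i},\qquad\delta F_1=0,\qquad\delta S=0$$
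is a tangent vector killed by $V'\to W$.

This vector changes $B'$ only at the $t_i$, where it applies $1+\varepsilon a_i\partial_x$ to the lattice. Here $\partial_x$ is an infinitesimal symplectic transformation, because
$$\langle\partial_x(h_1dx),\,h_2dx\rangle=\mathsf c(h_1h_2)\,dt\tag{7}$$
is symmetric.

The Serre dual of $H^1(\mathfrak{sp}(B')(-D))$ is $H^0((\mathrm{Sym}^2B')(D_F))$. By (7), a section $\phi$ pairs with our deformation to give $\sum a_i\,\mathrm{res}_i(\phi)$. If this vanishes on $\mathcal T$, there is $\eta\in H^0(\mathcal O(M))$ with $\mathrm{res}_i(\phi)=\eta(x_i)$ for all $i$.

Take $\Delta=D_{F/\Pi}+D_G+2D_P+\infty$, where $D_G$ is defined using a form with divisor $G$. Then $\Phi^*\Delta\ge M+2\infty$ and $\deg\Delta\le(2p+9)m$. Moreover
$$N\ge6p^3m-(2p+6)m>\rho(2p+10)m\ge\rho(\deg\Delta+2\rho).$$
Since $B'\subset B_\Pi$, Proposition 7 gives $\phi=0$. This proves smoothness.

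Finally, shrink $V'$ so that $(\ell,\theta)$ is smooth, and pull back along a smooth chart $Z\to\mathcal B$. Replace $Z$ by the open image of the pulled-back $\theta$. The pullback of $X_\lambda$ is then a locally closed union of fibres of an open surjection. So it is the preimage of a locally closed subset of $Z$. ∎

**Lemma 12.** Suppose $\lambda_1>m/4$. The set $Z_\lambda$ of $F\in V_*$ for which $f=F/P$ is cubefree and $E_f\cong E_\lambda$ has codimension at least $m/4$.

*Proof.* At a $3m$-generic point, choose $x_1,\dots,x_N$ and $\mathcal T$ as above. The vectors $F\sum a_i/(x-x_i)$, for $a\in\mathcal T$, are tangent to $V_*$. The argument of part 3 shows that they surject onto $H^1(\mathfrak{sp}(B_f))$, since its dual is contained in $H^0((\mathrm{Sym}^2B_\Pi)(D_F))$.

So $F\mapsto E_f$ is a smooth map to the stack of symplectic bundles at such a point. In that stack, the stratum of type $\lambda$ has codimension $h^1(\mathfrak{sp}(E_\lambda))\ge2\lambda_1-1\ge m/4$. Any component of $Z_\lambda$ with no $3m$-generic point has codimension at least $3m$. ∎

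## 6. Proof of Theorem 1

We use Katz's bound [K, Theorem 12]. An affine variety over a finite field, defined by $r$ equations of degree at most $\delta$ in $R$ variables, has total compactly supported Betti number at most $3(\delta+2)^{R+r}$. The bound of [WZ] would serve equally well.

Let $\alpha_k=|\operatorname{Aut}(E_\lambda)(\mathbb F_{q^k})|$. By the formula in Lemma 5,
$$2^{-n}\le\alpha_k\,q^{-k\dim\operatorname{Aut}E_\lambda}\le1.$$

**Lemma 13.** Let $Z$ be $Z_\lambda$, or the intersection of $X_\lambda$ with an $\mathbb F_q$-linear subspace of $V$. Then for all $k\ge1$,
$$\alpha_k\,|Z(\mathbb F_{q^k})|=\sum_j\pm\vartheta_j^k,$$
with at most $C^d$ terms and with signs and numbers $\vartheta_j$ independent of $k$.

*Proof.* We treat $X_\lambda$. The case of $Z_\lambda$ is the type I case for forms of degree $d-m$. We may assume $\lambda_1\le d/2$. Put $Q=q^k$, and split $Z$ according to the degree $e\in\{d-2,d-1,d\}$ of the polynomial $F(x)$. Adjoin the following data to $(F,S)$.

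1. The inverse of the leading coefficient of $F(x)$.
2. Polynomials $u_0,u_1,u_2$ of degree less than $e$ with $u_0F+u_1F'+u_2F''=1$. There are $Q^e$ choices if $F$ is cubefree, and none otherwise.
3. A homomorphism $E_\lambda(-1-d/2)\to B$ pulling $\langle\,,\rangle$ back to $F^{(p)}$ times the standard form. This is a $2n\times2n$ matrix of forms in $t$ of degree at most $d$.
4. For each column, regarded as a binary form in $x$, a factorization $f^nh$. Here $f=F$ in type I and $f=F/P$ in type II.
5. In type II, for each column, an element $u\in(\mathbb F_P\otimes\mathbb F_Q)[z]/z^p$ with $h\equiv(P/z)^nA_wu$, such that $A_wu$ satisfies (5), with the pairings computed by (4). There are $Q^m$ choices if the column lies in $B_{F,S}$, and none otherwise.

The homomorphisms in item 3 that admit the data of items 4 and 5 are exactly the isometries from $E_\lambda$ to $E_F$, respectively $E_{F,S}$. So each point of the chosen piece of $Z$ has $\alpha_k$ times a fixed power of $Q$ lifts, and other points have none.

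The system has $O(p^2d)$ variables and equations, all of degree at most $p$. Apply the trace formula and Katz's bound, and divide by that power of $Q$. ∎

If a signed power sum $\sum\pm\vartheta_j^k$ is $O(T^k)$, then after cancellation every $|\vartheta_j|\le T$. Apply this to $(q^k-1)\alpha_k\mathcal S_k$, using (6), Lemma 10, Proposition 11 and Lemma 13. For every step $(V,\beta)$ and every $\xi\ne0$, we get
$$|\mathcal S_1|\le C^dq^{\dim V-3m/2}.$$

Let $\delta_\lambda(V)=|X_\lambda(\mathbb F_q)|/|V(\mathbb F_q)|$. Detecting $\beta=0$ by summing over the $q^m$ values of $\xi$ gives
$$|\delta_\lambda(\ker\beta)-\delta_\lambda(V)|\le C^dq^{-m/2}.$$
Adding over all steps,
$$|\delta_\lambda(V_0)-\delta_\lambda(V_1)|\le C^dq^{-m/2}.\tag{8}$$
At most $(d+1)^n$ types occur. So the same bound holds for the cubefree densities $\delta(V)=\sum_\lambda\delta_\lambda(V)$.

In the same way, Lemmas 12 and 13 show that the sets $Z_\lambda$ with $\lambda_1>m/4$ together have density at most $C^dq^{-m/4}$ in $V_*(\mathbb F_q)$.

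Fix any cubefree $F\in V_*(\mathbb F_q)$ outside these sets. Then $E_{F,S}=(E_{F/P})^{\Lambda_S}(m/2)$. As $S$ varies, $\Lambda_S$ runs through all Lagrangians at the closed point $D_P$ that are transverse to a fixed one. Lemma 6 therefore gives
$$|\delta_\lambda(V_1)-\mu_n(E_\lambda)\,\delta(V_1)|\le C^dq^{-m/4}.$$

Define $\Psi(F)=\mathbf 1_{E_F\cong E_\lambda}-\mu_n(E_\lambda)$ for cubefree $F$, and $\Psi(F)=0$ otherwise. Combining the last estimate with (8), we have shown that for every effective $G$ of degree less than $m$,
$$\Big|\sum_{\operatorname{div}F\ge G}\Psi(F)\Big|\le C^dq^{\,d+1-\deg G-m/4}.\tag{9}$$

It remains to sieve. Let $G_0$ be the zero divisor or the point $\infty$. Summing over effective divisors $R$,
$$\sum_{\substack{F\text{ squarefree}\\ \operatorname{div}F\ge G_0}}\Psi(F)=\sum_R\operatorname{M\ddot ob}(R)\sum_{\operatorname{div}F\ge\max(2R,\,G_0)}\Psi(F).$$
There are at most $2q^j$ divisors $R$ of degree $j$. For $j<m/4$ use (9). For $j\ge m/4$ bound the inner sum trivially by $q^{d+1-2j}$. The total is at most $C^dq^{d+1-m/4}$ in absolute value.

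Take $d=2g+2$. Up to scalars, which do not affect the type, the two families $\epsilon=1,2$ consist of the squarefree forms that do, respectively do not, vanish at $\infty$. Each of these two sets of forms has at least $q^d/3$ elements. So in either family, the proportion of type $\lambda$ differs from $\mu_n(E_\lambda)$ by at most
$$C^dq^{1-m/4}\le C^dq^{-m/8}\le C^dq^{-g/(48p^3)}.$$
Sum over the types with $\lambda_1\le d/2$. Both laws have total mass 1, so their $\ell^1$-distance obeys a bound of the same form. Lemmas 4 and 5 complete the proof. ∎

**Proof of Corollary 3.** By (2), $\pi(r)\sim q^{-\gamma(r)}$ and $1-\pi(0)\sim q^{-1}$ as $q\to\infty$. Keep $g$ fixed. Theorem 1 and the Lang–Weil estimate show that, in the space of squarefree forms, the locus $a=r$ has codimension $\gamma(r)$ and a single geometric component of maximal dimension.

Likewise, the non-ordinary locus has a single component of codimension 1. It is cut out by the determinant of the Cartier–Manin matrix, so it has no other components. The space of squarefree forms maps smoothly onto $\mathcal H_g$ with connected fibres, so these statements descend. ∎

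## 7. Proof of Theorem 2

Let $p=3$, and fix $q$. Let $\Sigma$ be the set of squarefree forms of degree $d=2g+2$ with the required behaviour at $\infty$. At each closed point $v$ it is defined by a condition on $F\bmod v^3$, which excludes $0$. Let $\sigma_v$ be the density of this condition. Then $|\Sigma|\sim\sigma q^{d+1}$, where $\sigma=\prod_v\sigma_v$.

Let $r\ge1$ and $e=d/2+1-3r$. The sections of $E_F(-r)$ are the forms $h$ of degree $e$ for which $Fh\,dx$ is exact. Such a section vanishes nowhere exactly when $h$ is cubefree. There are $q-1$ nowhere vanishing sections if the $a$-number is $r$, and none otherwise. We count the pairs $(F,h)$ by first fixing $h$.

For cubefree $h$, the forms $F$ of degree $d$ with $Fh\,dx$ exact are the sections of the rank 2 bundle
$$\mathcal N_h=B_h(1+d/2-r)\subset\Phi_*\mathcal O(d).$$
It has degree $d/2+r-1$ and Euler characteristic $\chi=d/2+r+1$. Its summands have degree at most $d/3$, hence at least $d/6$. So it has $q^\chi$ sections, and for large $d$ they are equidistributed in the product of any fixed finite set of fibres.

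In particular there are at most $q^{e+1+\chi}=q^{d+3-2r}$ pairs. Thus
$$\pi_g(r)=O_q(q^{-2r})\quad\text{uniformly in }g.\tag{10}$$

Now fix $r$. Let $v$ have degree $j$, and put $Q=q^j$. The corresponding fibre of $\mathcal N_h$ is the plane orthogonal to $h\bmod v^3$ under the perfect pairing $\mathsf c(Fh)$. Each allowed $F\bmod v^3$ is orthogonal to $Q^2-1$ nonzero classes $h$. So the local density of pairs is
$$\frac{\sigma_vQ^3\,(Q^2-1)}{Q^3\cdot Q^2}=\sigma_v(1-Q^{-2}).$$
Impose the conditions on $F$ only at points of degree at most $J$. By the usual cubefree sieve for $h$, the number of pairs is asymptotic, as $d\to\infty$, to
$$q^{e+1+\chi}\prod_{\deg v\le J}\sigma_v(1-Q^{-2})\prod_{\deg v>J}(1-Q^{-3}).$$

We next bound the effect of the remaining points. The condition $\operatorname{div}F\ge2v$ defines a subsheaf of $\mathcal N_h$. Its colength is $2j$ if $h(v)\ne0$, and $j$ if $h(v)=0$. The second case occurs for at most $q^{e+1-j}$ forms $h$.

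This subsheaf lies in $\Phi_*\mathcal O(d-2j)$, so its summands have degree at most $(d-2j)/3$. Since it has rank 2, its $h^0$ either equals its Euler characteristic or is at most $1+(d-2j)/3$. The number of pairs removed by points of degree greater than $J$ is therefore at most
$$q^{e+1}\sum_{J<j\le d/2}\frac{q^j}{j}\Big(2q^{\chi-2j}+q^{1+(d-2j)/3}\Big)=O_q\Big(q^{e+1+\chi}\,(q^{-J}+1/d)\Big).$$

Let $d\to\infty$ and then $J\to\infty$. The number of pairs with $F\in\Sigma$ is asymptotic to
$$\sigma q^{d+3-2r}(1-q^{-1})(1-q^{-2}).$$
Dividing by $(q-1)|\Sigma|$ gives $\pi_g(r)\to q^{1-2r}(1-q^{-2})$. By (10) we may sum over $r\ge1$, which gives $\pi_g(0)\to1-q^{-1}$. ∎

## References

[CEZB] B. Cais, J. S. Ellenberg, D. Zureick-Brown, *Random Dieudonné modules, random p-divisible groups, and random curves over finite fields*, arXiv:1201.0822.

[E] J. S. Ellenberg, *Recent progress around Cohen–Lenstra heuristics*, arXiv:2606.06024.

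[EVW] J. S. Ellenberg, A. Venkatesh, C. Westerland, *Homological stability for Hurwitz spaces and the Cohen–Lenstra conjecture over function fields*, Ann. of Math. 183 (2016).

[GTW] D. Garton, J. L. Thunder, C. Weir, *The distribution of a-numbers of hyperelliptic curves in characteristic three*, arXiv:2403.00120.

[HK] C. Hooley, *On the number of points on a complete intersection over a finite field*, with an appendix by N. M. Katz, J. Number Theory 38 (1991).

[K] N. M. Katz, *Sums of Betti numbers in arbitrary characteristic*, Finite Fields Appl. 7 (2001).

[R] M. Raynaud, *Sections des fibrés vectoriels sur une courbe*, Bull. Soc. Math. France 110 (1982).

[ST] V. Shende, J. Tsimerman, *Equidistribution on the space of rank two vector bundles over the projective line*, arXiv:1307.8237.

[WZ] D. Wan, D. Zhang, *Betti number bounds for varieties and exponential sums*, arXiv:2501.12623.
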